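\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rig}{\mathrm{rig}}
\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Tr}{Tr}

\newtheorem{thmintro}{Theorem}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{exintro}[thmintro]{Example}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[The Boyarsky principle for overconvergent $F$-isocrystals]{The Boyarsky principle for overconvergent $F$-isocrystals and the slopes of Kummer covers}
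\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be an overconvergent $F$-isocrystal on a variety $X$ over $\F_q$, and let $f_1,\dots,f_r$ be invertible functions on $X$. We prove that the rigid cohomology of $M\otimes f_1^{s_1}\cdots f_r^{s_r}$, together with its Frobenius, depends analytically on $s$. This is an intrinsic form of Dwork's Boyarsky principle, valid in every degree and with no hypothesis on $X$, $M$, $f$ or the characteristic. We deduce a Gross--Koblitz formula for the associated character sums, and we show that the Frobenius slopes of the covers $y_i^{q^n-1}=f_i$ concentrate on finitely many values as $n\to\infty$.
\end{abstract}

\maketitle

\section*{Introduction}

The formula of Gross and Koblitz \cite{GK} expresses all Gauss sums in characteristic $p$ through a single locally analytic function, Morita's $\Gamma_p$. The cohomological reason \cite{Boy} is that $\Gamma_p(s)$ is, up to an elementary factor, the matrix of Frobenius on the cohomology of $x^se^{\pi x}$. From this case Dwork \cite{Dw83} drew a general expectation, the \emph{Boyarsky principle}: when cohomology is parametrized rationally by a multiplicative character, its Frobenius should vary locally analytically with the character.

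The principle has been established for the Gauss hypergeometric function \cite{Dw83}, for exponential modules attached to generalized hypergeometric series \cite{Dw90}, \cite{DL}, and by F.~Loeser for a class of holonomic $\mathcal D$-modules on tori \cite{Lo}. These results start from an algebraic object in characteristic zero. Its de Rham cohomology supplies the parametrization, and has to be compared with the $p$-adic cohomology. A variety or a coefficient in characteristic $p$ does not in general come with such an object.

Here we construct the parametrization from the geometry in characteristic $p$. This removes two kinds of restrictions:
\begin{enumerate}
\item the variety is arbitrary (it may be singular or not liftable), and so are the prime $p$ and the cohomological degree;
\item the coefficient is an arbitrary overconvergent $F$-isocrystal, with no condition on its ramification.
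\end{enumerate}

Let $X$ be a variety over $\F_q$, let $M$ be an overconvergent $F$-isocrystal on $X$ over a $p$-adic field $K$, and let $f:X\to\Gm^r$ be a morphism. Put $\Sigma=(\Z_{(p)}\cap[0,1])^r$. For $s\in\Sigma$ we have a Kummer isocrystal $f^s$, and we set
\[
H^i(s):=H^i_{\rig}(X,M\otimes f^s).
\]
Write $s=qs'-a$ with $a\in\{0,\dots,q-1\}^r$ and $s'=\delta(s)\in\Sigma$. Frobenius is a linear map $F_s:H^i(s')\to H^i(s)$. Let $T=K\langle u_1,\dots,u_r\rangle$ be the Tate algebra, and let $\tau_a(u)=qu-a$. Our main result is the following.

\begin{thmintro}[Thm.~\ref{thm:main}]\label{i:main}
There are a bounded complex $C$ of finite projective $T$-modules and morphisms $\Psi_a:\tau_a^*C\to C$ such that, for all $s=qs'-a$ in $\Sigma$, the fibre $C(s)$ has cohomology $H^*(s)$ and $\Psi_a(s'):C(s)\to C(s')$ induces $F_s^{-1}$.
\end{thmintro}

The complex $C$ is a $p$-adic counterpart of the $\ell$-adic Mellin transform of Gabber and Loeser \cite{GL}. No character is excluded, so taking traces gives an exact formula. Let $\omega$ be the Teichm\"uller character and $t_M$ the trace function of $M$.

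\begin{thmintro}[Thm.~\ref{thm:GK}]\label{i:GK}
There are square matrices $\Gamma^+,\Gamma^-$ of functions on $\Z_p^r$, analytic on each closed polydisc $|s+a|\le|q|$, with the following property. For all $n\ge1$, all $j\in\{0,\dots,q^n-1\}^r$, and $s=j/(q^n-1)$,
\[
\sum_{x\in X(\F_{q^n})}t_M(x)\,\omega(f(x))^{-j}
=\sum_{\pm}\pm\Tr\bigl(\Gamma^\pm(\delta^{n-1}s)\cdots\Gamma^\pm(\delta s)\,\Gamma^\pm(s)\bigr).
\]
\end{thmintro}

The archimedean distribution of such sums, as the character varies, is the subject of Katz's book \cite{Katz}. As an application we describe the distribution of the $p$-adic valuations of the Frobenius eigenvalues.

\begin{thmintro}[Thm.~\ref{thm:slopes}, Cor.~\ref{cor:covers}]\label{i:slopes}
For each $i$ there are $h\ge0$ and real numbers $\lambda_1\le\dots\le\lambda_h$ with the following property. For every $\varepsilon>0$, the proportion of $s=j/(q^n-1)$ for which $H^i(s)$ has dimension $h$, and slopes within $\varepsilon$ of $\lambda_1,\dots,\lambda_h$, tends to $1$ as $n\to\infty$. In particular the slopes of the Kummer covers $y_1^{q^n-1}=f_1,\dots,y_r^{q^n-1}=f_r$ have a limit distribution with finite support.
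\end{thmintro}

\begin{exintro}
Let $q=p$, $X=\Gm$, $f=x$, and let $M$ be Dwork's exponential isocrystal. The sums of Theorem~\ref{i:GK} are then Gauss sums. By Stickelberger's theorem their valuations are given by the sum of the digits of $j$. Theorem~\ref{i:slopes} holds for $i=1$ with $h=1$ and $\lambda_1=1/2$, and it is the law of large numbers for these digits. In general the $\lambda_k$ are, up to sign, the Lyapunov exponents of a product of matrices driven by the digits.
\end{exintro}

The closest result to Theorem~\ref{i:slopes} that we know is Tamagawa's limit formula for the average $p$-rank of the abelian covers of exponent $p^n-1$ of a curve \cite{Ta}, which concerns the slope zero. For covers of fixed degree and generic branch points see \cite{Bl}. The behavior of $\Z_p$-towers is quite different: in the cases of \cite{DWX} and \cite{KZ} the slopes become uniformly distributed in $[0,1]$.

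The obstacle to Theorem~\ref{i:main} is that $x^s$ is not a convergent isocrystal when $s\notin\Z_p^r$, so rigid cohomology cannot be applied to the family. However, when $s$ is congruent modulo $p$ to an integer vector, the Taylor series of $x^s$ still converges on divided power thickenings. This is enough to compare two liftings of a morphism, and the family becomes a logarithmic \emph{crystal} over a disc. Kedlaya's semistable reduction theorem then allows us to work with logarithmic crystalline cohomology. For a fixed coefficient, this way of computing rigid cohomology is due to Shiho \cite{Sh}, Tsuzuki \cite{Ts} and Nakkajima \cite{Na}. The relation with Dwork's rational bases, and the limits of our results, are discussed in Sections~\ref{sec:rational} and~\ref{sec:note}.

\section{Notations}

Throughout, $k=\F_q$ has characteristic $p$, $W=W(k)$, and $K$ is a finite totally ramified extension of $W[1/p]$ with ring of integers $\cO_K$. The valuation $v$ is normalized by $v(q)=1$. A \emph{variety} is a separated $k$-scheme of finite type. We denote by $F$ the $q$-power Frobenius. It is $k$-linear, and all Frobenius structures are $K$-linear. We refer to \cite{LS} for rigid cohomology, and we fix $X$, $M$ and $f=(f_1,\dots,f_r)$ as in the introduction.

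\subsection{Exponents}
For $s\in\Z_p^r$ let $a(s)\in\{0,\dots,q-1\}^r$ be defined by $s+a(s)\in q\Z_p^r$, and put
\[
s'=\delta(s):=(s+a(s))/q .
\]
Then $-s=\sum_{i\ge0}a(\delta^is)q^i$, so $\delta$ acts on $\Z_p^r$, with its Haar measure, as a one-sided Bernoulli shift. The set $\Sigma$ is dense in $\Z_p^r$ and stable under $\delta$.

Let $x^s$ be the overconvergent isocrystal on $\Gm^r$ given by the connection $d+\sum s_i\,dx_i/x_i$, and let $f^s$ be its pull-back to $X$. We have $F^*(x^s)=x^{qs}$. For $b\in\Z^r$, multiplication by the function $x^{-b}$ is an isomorphism $\mu_b:x^{s-b}\to x^s$. The map $F_s$ is the composite
\begin{equation}\label{eq:Fs}
F_s:\;H^i(s')\xrightarrow{\ \Phi\ }H^i_{\rig}(X,M\otimes f^{qs'})\xrightarrow{\ \mu_{a(s)}^{-1}\ }H^i(s),
\end{equation}
where $\Phi$ is pull-back by $F$ followed by $F^*M\cong M$.

\subsection{Logarithmic isocrystals}
A \emph{pair} $(Y,D)$ is a smooth variety with a strict normal crossings divisor. We regard it as a log scheme, and we write $Y^\circ=Y\setminus D$. Differential forms and de Rham complexes $\DR$ are always logarithmic.

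A pair is \emph{small} if $Y$ is affine and has an \'etale map $t:Y\to\mathbb A^e$ with $D=\{t_1\cdots t_e=0\}$. Some $t_j$ may be units, so every pair is covered by small ones. A small pair has a unique lifting $\cV$ that is \'etale over the formal affine space over $W$, and $t_j\mapsto t_j^q$ defines a lifting $\varphi:\cV\to\cV$ of $F$. On a module with connection over $\cV$ we set
\[
\theta_j=\nabla(t_j\partial/\partial t_j),\qquad
\theta^{\langle\nu\rangle}=\prod_j\prod_{0\le i<\nu_j}(\theta_j-i)\qquad(\nu\in\mathbb N^e).
\]

By a \emph{log isocrystal} we mean a locally free convergent log isocrystal (\cite{Sh}, \cite[\S6]{KeI}). On a small pair this is a finite projective $\cO(\cV_K)$-module with an integrable connection such that $\|\theta^{\langle\nu\rangle}w/\nu!\|\,\eta^{|\nu|}\to0$ for all sections $w$ and all $\eta<1$. Its pull-backs by two liftings $g,g'$ of the same morphism are identified by the Taylor series
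\begin{equation}\label{eq:taylor}
\sum_\nu\frac{z^\nu}{\nu!}\,\theta^{\langle\nu\rangle},\qquad z_j=g'^*t_j/g^*t_j-1 .
\end{equation}
Its \emph{exponents} are the eigenvalues of its residues. We use the following three results.

\begin{theorem}[Kedlaya]\label{thm:ked}
\leavevmode
\begin{enumerate}
\item \textup{\cite[Thm.~2.4.4]{KeIV}} For every overconvergent $F$-isocrystal on a smooth variety $U$ there are a proper pair $(Y,D)$ and an alteration $Y^\circ\to U$ such that the pull-back extends to a log isocrystal on $(Y,D)$ with nilpotent residues.
\item \textup{\cite[Thm.~6.4.5]{KeI}} On a proper pair, the restriction from log isocrystals with nilpotent residues to overconvergent isocrystals on $Y^\circ$ is fully faithful.
\end{enumerate}
\end{theorem}

\begin{theorem}[{Caro--Tsuzuki \cite[Thm.~1.1.1]{CT}}]\label{thm:CT}
Let $N$ be a log isocrystal on a small pair, whose exponents are rational and are not positive integers. Then $R\Gamma(\cV_K,\DR(N))\to R\Gamma(\cV_K,j^\dagger\DR(N))$ is an isomorphism, where $j^\dagger$ denotes sections overconvergent along $D$.
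\end{theorem}

\begin{theorem}[{Tsuzuki \cite{Ts}, see also \cite{ChT}, \cite{ZB}}]\label{thm:descent}
Rigid cohomology with coefficients in an overconvergent isocrystal satisfies cohomological descent for proper hypercoverings of the variety, and for finite open coverings of a compactification.
\end{theorem}

We also need integral structures. The following lemma is standard.

\begin{lemma}\label{lem:lattice}
Every log isocrystal $E$ on a pair $(Y,D)$ is of the form $\cE[1/p]$, where $\cE$ is a log crystal on $Y\otimes_k\cO_K/p$ over $\cO_K$ whose values on the small liftings are coherent and $p$-torsion free.
\end{lemma}

\begin{proof}
Call a coherent lattice in $E$, on a small lifting, \emph{stable} if the $\theta_j$ preserve it. Its connection is then topologically quasi-nilpotent, since $\theta^{\langle\nu\rangle}w\to0$. So it defines a crystal \cite[6.2]{Kato}, and by \eqref{eq:taylor} the notion does not depend on the lifting. If $w_1,\dots,w_c$ generate $E$ locally, the elements $\theta^{\langle\nu\rangle}w_i$ form a bounded set and generate a stable lattice.

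Let $L,L'$ be stable lattices on two open sets $U,U'$. After scaling we have $p^cL'\subset L\subset L'$ on $U\cap U'$, for some $c$. The sections of $L'$ whose restriction to $U\cap U'$ lies in $L$ form a stable lattice on $U'$, and it glues with $L$. We conclude by induction on a finite covering.
\end{proof}

\section{Crystalline complexes attached to the twists}

\subsection{A semistable hypercovering}
Let $P=(\mathbb P^1)^r$, with the boundary of $\Gm^r$ as divisor. Choose a compactification $\overline X$ of $X$ on which $f$ extends to a morphism $\overline X\to P$.

\begin{lemma}\label{lem:hyper}
There is a simplicial proper pair $(Y_\bullet,D_\bullet)$ over $\overline X$ such that $Y_n^\circ$ is the inverse image of $X$, $Y_\bullet^\circ\to X$ is a proper hypercovering, and the pull-back of $M$ to $Y_n^\circ$ extends to a log isocrystal $E_n$ with nilpotent residues. The $E_n$ are compatible with the simplicial maps, and carry compatible isomorphisms $F^*E_n\cong E_n$.
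\end{lemma}

\begin{proof}
Apply \cite[Thm.~4.1]{dJ} to the components of $X$, and then Theorem~\ref{thm:ked}(1). We get a proper pair $Y$ to which $M$ extends, with $Y^\circ\to X$ proper and surjective. Altering the closure of $Y^\circ$ in $Y\times\overline X$ gives $Y_0$. The $Y_n$ are then built inductively as in \cite[6.2.5]{De}, with alterations in place of resolutions. The residues of a pull-back are linear combinations of commuting residues, so nilpotence is preserved, and pull-back from $Y$ gives $E_n$. The compatibilities follow from Theorem~\ref{thm:ked}(2).
\end{proof}

Each $Y_n\to P$ is a morphism of log schemes, which we again denote by $f$.

\subsection{Embeddings}\label{sec:emb}
From now on we use only the face maps; this does not change the cohomology of a total complex. For each $n$ let $V_n\to Y_n$ be the disjoint union of a finite covering by small open sets, and let $\cV_n$ be its lifting. A nonempty subset $\alpha\subset\{0,\dots,n\}$ defines a face map $Y_n\to Y_{|\alpha|-1}$. Let $V_{n,0}$ be the fibre product over $Y_n$ of the pull-backs of the $V_{|\alpha|-1}$, for all $\alpha$. Let $V_{n,\bullet}$ be the \v Cech nerve of the open covering $V_{n,0}\to Y_n$. Since the $Y_n$ are separated, $V_{n,l}$ is affine, and we have a closed immersion of log schemes
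\[
V_{n,l}\hookrightarrow\cP_{n,l}:=\widehat P_W\times\prod_\alpha(\cV_{|\alpha|-1})^{l+1},
\]
whose first component is $f$. The face maps in $n$ and in $l$ lift to projections between the $\cP_{n,l}$. They commute with the product $\varphi$ of the Frobenius liftings, where $\varphi(x_i)=x_i^q$ on $\widehat P_W$.

Let $R_{n,l}$ be the ring of the $p$-adically completed logarithmic divided power envelope of this immersion, and let $\cT_{n,l}$ be its logarithmic tube over $K$ (\cite[\S5]{Kato}, \cite[\S2.2]{Sh}). Both are functorial, and they have the following description \cite[6.5]{Kato}. Let $V$ be a connected component of $V_{n,l}$, and let $\mathrm{pr}$ be the projection of $\cP_{n,l}$ onto one of its factors $\cV_n$. It identifies $V$ with the special fibre of a small open $\cV\subset\cV_n$. Lift the map from $V$ to the product of the other factors to a map $g$ defined on $\cV$. If $y_j$ are the coordinates of those factors, put $z_j=y_j/g^*y_j-1$. Then, over $V$,
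\begin{equation}\label{eq:local}
R_{n,l}=\cO(\cV)\,\widehat\otimes_W\,W\langle z\rangle^{\mathrm{PD}},\qquad
\cT_{n,l}=\cV_K\times\{|z_j|<1\}.
\end{equation}
In particular there is a natural map $\cO(\cT_{n,l})\to R_{n,l}\otimes_WK$. The projection $\mathrm{pr}$ commutes with $\varphi$.

\subsection{The complexes}
Let $B$ be either $\cO_K$ or $\cO_K\langle u_1,\dots,u_r\rangle$. Let $m\ge0$ be an integer, and let
\begin{equation}\label{eq:adm}
\sigma\in\Z^r+pB^r .
\end{equation}
On $\widehat P_B$ consider the line bundle with connection
\[
\cK(\sigma,m):=\Bigl(\cO\bigl(m\textstyle\sum_i\{x_i=0\}\bigr),\ d+\sum_i\sigma_i\,dx_i/x_i\Bigr).
\]
By \eqref{eq:adm}, the operator $\theta_i=\nabla(x_i\partial/\partial x_i)$ acts modulo $p$ on each monomial by an element of $\F_p$. Hence $\theta_i^p\equiv\theta_i$ modulo $p$, the connection is topologically quasi-nilpotent, and $\cK(\sigma,m)$ is a log crystal over the divided power base $(B,pB)$ \cite[6.2]{Kato}.

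\begin{definition}
Pull back $E_n(\cT_{n,l})$ and $\cK(\sigma,m)$ to $(R_{n,l}\widehat\otimes_WB)[1/p]$, and form the de Rham complex of their tensor product, with differential forms on $\cP_{n,l}$. We denote by $\cC(\sigma,m)$ the total complex over all $n,l\ge0$.
\end{definition}

Only the differential depends on $\sigma$. If $B[1/p]=T$, each term has the form $L\langle u\rangle$ for a Banach space $L$. For $s\in\Z_p^r$ the sequence $(u_i-s_i)_i$ is regular on such a module, so
\begin{equation}\label{eq:bc}
\cC(\sigma,m)\otimes^{\mathbb L}_{T,\,u\mapsto s}K=\cC(\sigma(s),m).
\end{equation}

We have $\varphi^*\cK(\sigma,m)=\cK(q\sigma,qm)$. For $b\in\{0,\dots,m'-m\}^r$, multiplication by $x^{-b}$ is a horizontal map $\cK(\sigma-b,m)\to\cK(\sigma,m')$. We obtain $B$-linear maps of complexes
\begin{equation}\label{eq:maps}
\Phi:\cC(\sigma,m)\to\cC(q\sigma,qm),\qquad
\mu_b:\cC(\sigma-b,m)\to\cC(\sigma,m'),
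\end{equation}
which commute with specialization and satisfy $\Phi\mu_b=\mu_{qb}\Phi$.

For a fixed $n$, choose a lattice $\cE_n$ in $E_n$ by Lemma~\ref{lem:lattice}, and put
\[
\cN:=\cE_n\otimes f^*\cK(\sigma,m).
\]
This is a log crystal on $Y_n\otimes_kB/p$ over $B$. We do not need any compatibility between the lattices for different $n$. With the notation of \eqref{eq:local}, let $N$ be the value of $\cN$ on $\cV_B$. Its value on the envelope is $\mathrm{pr}^*N$, and
\begin{equation}\label{eq:poincare}
\mathrm{pr}^*:\DR(N)\longrightarrow\DR(\mathrm{pr}^*N)=\DR(N)\,\widehat\otimes_W\DR(W\langle z\rangle^{\mathrm{PD}})
\end{equation}
is a homotopy equivalence, by integration in the divided power variables. After inverting $p$, the target is the contribution of $V$ to $\cC(\sigma,m)$.

\section{Analytic variation of Frobenius}

\subsection{Three properties of the complexes}

\begin{proposition}\label{prop:finite}
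Each $H^j(\cC(\sigma,m))$ is a finite $B[1/p]$-module.
\end{proposition}

\begin{proof}
The filtration by $n$ gives a first quadrant spectral sequence, so we may fix $n$. The corresponding complex is $L[1/p]$, where $L$ is the total complex over $l$ of the de Rham complexes of $\cN$ on the envelopes. By \eqref{eq:poincare} the terms of $L$ are $p$-adically complete and $p$-torsion free.

The complex $L/p$ computes the log crystalline cohomology of $\cN/p$ over $B/p$ \cite[2.20]{HK}. By \cite[6.4]{Kato} this is the hypercohomology of the de Rham complex of a coherent sheaf on the proper $B/p$-scheme $Y_n\otimes_kB/p$. It is therefore finite over the noetherian ring $B/p$, and so is the submodule $H^j(L)/p$ of $H^j(L/p)$.

Choose cocycles $w_1,\dots,w_c$ generating $H^j(L)/p$. Every cocycle can be written $\sum b_iw_i+dy+pw'$, with $b_i\in B$ and $w'$ a cocycle. Iterating, and using completeness, we see that the $w_i$ generate $H^j(L)$.
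\end{proof}

\begin{proposition}\label{prop:frob}
The map $\Phi:\cC(\sigma,m)\to\cC(q\sigma,qm)$ is a quasi-isomorphism.
\end{proposition}

\begin{proof}
It suffices to treat one component $V$ of one $V_{n,l}$. Since $\mathrm{pr}$ commutes with $\varphi$, by \eqref{eq:poincare} we are reduced to the map
\[
\varphi^*:\DR(N)[1/p]\to\DR(\varphi^*N)[1/p]
\]
on $\cV_B$. Both sides are Koszul complexes of the commuting operators $\theta_j$. We have
\[
\varphi^*N=\bigoplus_{\nu\in\{0,\dots,q-1\}^e}t^\nu\otimes N,
\]
and $\theta_j$ acts on the summand of index $\nu$ as $\nu_j+q\theta_j$ acts on $N$. If $\nu_j\ne0$ then $q/\nu_j\in p\Z_p$, so $\nu_j+q\theta_j=\nu_j(1+(q/\nu_j)\theta_j)$ is invertible on $N[1/p]$. The summands with $\nu\neq0$ are thus acyclic. In degree $i$, the map $\varphi^*$ is multiplication by $q^i$ onto the summand $\nu=0$.
\end{proof}

\begin{proposition}\label{prop:comp}
Let $B=\cO_K$ and $\sigma\in(\Z_{(p)}\cap[0,m])^r$. There is an isomorphism
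\[
\cC(\sigma,m)\simeq R\Gamma_{\rig}(X,M\otimes f^\sigma)
\]
in the derived category. These isomorphisms are compatible with $\Phi$ and with the $\mu_b$.
\end{proposition}

\begin{proof}
Since $\sigma\in\Z_p^r$, the series $(1+z)^{\sigma_i}$ converge for $|z|<1$. So $G=E_n\otimes f^*\cK(\sigma,m)$ is a log isocrystal, which extends the pull-back of $M\otimes f^\sigma$. Let $]V_{n,l}[$ be the ordinary tube in $\cP_{n,l}$. We have maps
\begin{multline*}
\cC(\sigma,m)\xleftarrow{\ (1)\ }R\Gamma(\cT_{\bullet,\bullet},\DR(G))
\xrightarrow{\ (2)\ }R\Gamma(\cT_{\bullet,\bullet},j^\dagger\DR(G))\\
\xleftarrow{\ (3)\ }R\Gamma(]V_{\bullet,\bullet}[,\ j^\dagger\DR(M\otimes f^\sigma)).
\end{multline*}
To define $(1)$ we use that the $\cT_{n,l}$ are quasi-Stein, so that $R\Gamma$ is computed by global sections. The map $(3)$ is pull-back along $\cT_{n,l}\to\,]V_{n,l}[$. All three maps commute with pull-back by $\varphi$ and with multiplication by $x^{-b}$. By Theorem~\ref{thm:descent} the last term is $R\Gamma_{\rig}(X,M\otimes f^\sigma)$.

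We check that the three maps are isomorphisms on each component $V$. By \eqref{eq:poincare} and the Poincar\'e lemma for an open polydisc, $\mathrm{pr}^*$ identifies the first two terms with $R\Gamma(\cV_K,\DR(G))$. By \eqref{eq:local}, both $\cT_{n,l}$ and $]V_{n,l}[$ are, over $V$, tubes of $V$ in formal schemes smooth over $\cV$. Since rigid cohomology does not depend on the frame \cite[\S6.5]{LS}, $\mathrm{pr}^*$ identifies the last two terms with $R\Gamma(\cV_K,j^\dagger\DR(G))$. Hence $(1)$ and $(3)$ are isomorphisms, and $(2)$ is the map of Theorem~\ref{thm:CT}.

It remains to compute the exponents of $G$ along a component of $D_n$. Let $e_i$ be the order of $f_i$ along it. The exponent of $\cK(\sigma,m)$ is $\sigma_i-m$ along $x_i=0$, and $-\sigma_i$ along $x_i=\infty$. As $E_n$ has nilpotent residues, the only exponent of $G$ is
\[
\sum_{e_i>0}e_i(\sigma_i-m)+\sum_{e_i<0}e_i\sigma_i .
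\]
This rational number is $\le0$, because $0\le\sigma_i\le m$. So Theorem~\ref{thm:CT} applies.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{thm:main}
There exist a bounded complex $C$ of finite projective $T$-modules, morphisms of complexes $\Psi_a:\tau_a^*C\to C$ for $a\in\{0,\dots,q-1\}^r$, and isomorphisms $H^i(C(s))\cong H^i(s)$ for all $i$ and all $s\in\Sigma$, with the following property. For all $s\in\Sigma$ the map $F_s$ is bijective, and
\[
\Psi_{a(s)}(s'):C(s)\longrightarrow C(s')
\]
induces $F_s^{-1}$.
\end{theorem}

\begin{proof}
The exponent $qu$ satisfies \eqref{eq:adm}. Put $\cC=\cC(qu,q)$. For $s\in\Sigma$, Propositions~\ref{prop:comp} and~\ref{prop:frob}, together with \eqref{eq:bc}, give
\begin{equation}\label{eq:ident}
R\Gamma_{\rig}(X,M\otimes f^s)\simeq\cC(s,1)\xrightarrow[\sim]{\ \Phi\ }\cC(qs,q)=\cC\otimes^{\mathbb L}_{T,s}K .
\end{equation}

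We first truncate $\cC$. There is an integer $c$ such that $H^j(s)=0$ for all $j>c$ and all $s$. Indeed, rigid cohomology of $X$ is computed, through a fixed finite covering of $\overline X$, by bounded de Rham complexes on tubes of finite cohomological dimension. Fix $s\in\Sigma$, and let $\cC_i$ be the quotient of $\cC$ by $u_1-s_1,\dots,u_i-s_i$. By Proposition~\ref{prop:finite} and the long exact sequences, the $H^j(\cC_i)$ are finite $T$-modules, and $H^j(\cC_{i-1})/(u_i-s_i)$ injects into $H^j(\cC_i)$. Nakayama's lemma and descending induction on $i$ show that, for $j>c$, the localization of $H^j(\cC)$ at $s$ is zero. Thus $\cC$ and its canonical truncation $\cC_{\le c}$ have the same derived fibre at each $s\in\Sigma$.

The ring $T$ is regular of finite dimension. So $\cC_{\le c}$ is quasi-isomorphic to a bounded complex $C$ of finite projective modules, placed in degrees $\le c$. Now \eqref{eq:ident} gives the isomorphisms $H^i(C(s))\cong H^i(s)$.

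Next consider the following composite in the derived category of $T$-modules, in which the first arrow is induced by the substitution $u\mapsto qu-a$:
\[
\tau_a^*C\longrightarrow\cC(q^2u-qa,\,q)\xrightarrow{\ \mu_{qa}\ }\cC(q^2u,\,q^2)\xrightarrow{\ \Phi^{-1}\ }\cC(qu,q)=\cC .
\]
The map $\mu_{qa}$ is defined because $0\le qa_i\le q^2-q$, and $\Phi^{-1}$ exists by Proposition~\ref{prop:frob}. Since $\tau_a^*C$ lies in degrees $\le c$, the composite factors through $\cC_{\le c}\simeq C$. Since $\tau_a^*C$ is a bounded complex of projective modules, the resulting morphism is represented by a map of complexes $\Psi_a$.

Finally let $s\in\Sigma$ and $a=a(s)$. The fibre of $\Psi_a$ at $s'$ is $\Phi^{-1}\mu_{qa}:\cC(qs,q)\to\cC(qs',q)$. Through \eqref{eq:ident} it becomes
\[
\Phi^{-1}(\Phi^{-1}\mu_{qa})\Phi=\Phi^{-1}\mu_a:\ \cC(s,1)\to\cC(qs',q)\to\cC(s',1).
\]
Proposition~\ref{prop:comp} applies to these three complexes, and by \eqref{eq:Fs} the composite is $F_s^{-1}$.
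\end{proof}

\subsection{Rational bases}\label{sec:rational}
When the situation lifts well to characteristic zero, the construction gives the principle in Dwork's original form. Assume that $X$ is the special fibre of $\mathcal X=\mathcal Y\setminus\mathcal D$, where $\mathcal Y$ is smooth and projective over $W$ and $\mathcal D$ is a relative strict normal crossings divisor. Assume that $f$ lifts to $\tilde f:\mathcal Y\to P_W$ with $\tilde f(\mathcal X)\subset\Gm^r$, and that $M$ extends to a log isocrystal $E$ with nilpotent residues. By GAGA, $E$ is an algebraic connection on $\mathcal Y_K$.

\begin{proposition}\label{prop:rational}
Let $\mathbf e(s)$ be a basis of $H^i_{\mathrm{dR}}(\mathcal X_{K(s)},E\otimes\tilde f^s)$ over the field of rational functions $K(s)$. Fix $a$, and a polydisc $|s'-c|\le|p|$ with $c\in\Z^r$. For $s=qs'-a\in\Sigma$, with $s'$ outside a proper analytic subset of this polydisc, the matrix of $F_s$ in the bases $\mathbf e(s')$, $\mathbf e(s)$ is the value at $s'$ of a fixed matrix of meromorphic functions.
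\end{proposition}

\begin{proof}
Take $Y_\bullet$ constant, and take for $\cV_n$ a disjoint union of open subsets of the completion of $\mathcal Y$. The inclusions and $\tilde f$ provide maps $g$, as in Section~\ref{sec:emb}, that are compatible with all faces. Restriction to $z=0$ is inverse to \eqref{eq:poincare} on cohomology. So $\cC(\sigma,m)$ computes the de Rham cohomology of $E\otimes\tilde f^*\cK(\sigma,m)$ on the completion of $\mathcal Y_B$. By GAGA it is the derived base change, along $s\mapsto\sigma$, of the analogous algebraic complex over $K[s]$. Over $K(s)$ each exponent is zero or nonconstant, so the latter complex computes $H^*_{\mathrm{dR}}(\mathcal X_{K(s)},E\otimes\tilde f^s)$ \cite[II.3.14]{De70}.

Take $\sigma=c+pu$. The $T$-linear map $\Phi:\cC(\sigma,1)\to\cC(q\sigma,q)$ has a matrix over $\mathrm{Frac}(T)$ in the bases $\mathbf e(\sigma)$, $\mathbf e(q\sigma)$. The map $\mu_a$ is multiplication by $\tilde f^{-a}$, and its matrix is rational and invertible. Outside a proper analytic subset the cohomology in degree $i$ commutes with specialization, and we conclude by Proposition~\ref{prop:comp}.
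\end{proof}

\section{A Gross--Koblitz formula}

\subsection{Character sums}
For $x\in X(\F_{q^n})$ let $t_M(x)$ be the trace of the $n$-th iterate of the Frobenius structure on the fibre $M_x$. We write $\omega(f(x))^{-j}=\prod_i\omega(f_i(x))^{-j_i}$.

\begin{theorem}\label{thm:GK}
There are integers $h^\pm\ge0$ and matrices $\Gamma^\pm_a\in M_{h^\pm}(T)$ such that the functions $\Gamma^\pm(s):=\Gamma^\pm_{a(s)}(s')$ satisfy
\[
\sum_{x\in X(\F_{q^n})}t_M(x)\,\omega(f(x))^{-j}
=\sum_{\pm}\pm\Tr\bigl(\Gamma^\pm(\delta^{n-1}s)\cdots\Gamma^\pm(s)\bigr)
\]
for all $n\ge1$, all $j\in\{0,\dots,q^n-1\}^r$, and $s=j/(q^n-1)$.
\end{theorem}

\begin{proof}
The left side is additive for stratifications of $X$, and the right side for block sums. So we may assume that $X$ is smooth of pure dimension $e$.

We have $\delta^ns=s$ and $\sum_{i<n}a(\delta^is)q^i=j$. The isomorphism $\mu_j^{-1}:f^{q^ns}\to f^s$ is therefore an $F^n$-structure on $f^s$, and it acts on the fibre at $x\in X(\F_{q^n})$ by $\omega(f(x))^j$. Put $G=M^\vee\otimes f^s$. On its cohomology, $F^n$ acts as $F_s\circ F_{\delta s}\circ\dots\circ F_{\delta^{n-1}s}$. By the trace formula \cite[Thm.~6.3]{ELS} for $G^\vee$ over $\F_{q^n}$, and Poincar\'e duality \cite[Thm.~1.2.3]{KeFin}, the left side equals
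\[
\sum_i(-1)^i\Tr\bigl(F^n\mid H^i_{c,\rig}(X,G^\vee)\bigr)
=q^{ne}\sum_i(-1)^i\Tr\bigl(F^{-n}\mid H^i_{\rig}(X,G)\bigr).
\]
Apply Theorem~\ref{thm:main} to $M^\vee$. Then $F^{-n}$ is induced by the endomorphism
\[
\Psi_{a(\delta^{n-1}s)}(\delta^ns)\circ\dots\circ\Psi_{a(s)}(\delta s)
\]
of $C(s)$, and the alternating trace can be computed on the terms of $C(s)$. Let $C^+$ and $C^-$ be the sums of the terms of $C$ of even and of odd degree. Write $C^\pm$ as a direct summand of $T^{h^\pm}$, and let $\Gamma_a^\pm$ be the matrix of $q^e\Psi_a$, extended by zero on the complement. This gives the formula.
\end{proof}

\section{Slopes of Kummer covers}

For $d$ prime to $p$, let $n(d)$ be the order of $q$ modulo $d$, and put
\[
S_d:=\{j/d\;;\;j\in\{0,\dots,d-1\}^r\}\subset\Sigma .
\]
The map $\delta$ permutes $S_d$, and $\delta^{n(d)}$ is the identity on it. We give $S_d$ the uniform probability measure. A sequence of such integers $d$ is called \emph{moderate} if $d\to\infty$ and $n(d)=O(\log d)$. The sequences $q^n-1$ and $q^n+1$ are moderate.

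\subsection{Products along periodic orbits}
For $U\in M_h(\cO_K)$ and $0\le k\le h$, let $w_k(U)$ be the smallest valuation of a $k\times k$ minor. Let $\nu_k(U)$ be the sum of the $k$ smallest valuations of eigenvalues. If $\det U\neq0$, both are convex functions of $k$, they agree for $k=0$ and $k=h$, and
\begin{equation}\label{eq:ineq}
w_k(U)\le\nu_k(U)\le v(\Tr\wedge^kU),\qquad w_k(U'U)\ge w_k(U')+w_k(U).
\end{equation}

The next proof uses an ultrametric form of the avalanche principle of Goldstein and Schlag \cite{GS}. For related results over the reals see \cite{Kal} and \cite{AS}.

\begin{proposition}\label{prop:erg}
Let $A:\Z_p^r\to M_h(\cO_K)$ be a function such that
\begin{enumerate}
\item for all $m\ge1$, $A(s)$ modulo $q^{m-1}$ depends only on $s$ modulo $q^m$;
\item $v(\det A)$ is integrable for the Haar measure.
\end{enumerate}
Put $A_m(s)=A(\delta^{m-1}s)\cdots A(s)$. There are real numbers $L_0,\dots,L_h$ such that, along every moderate sequence, $\nu_k(A_{n(d)}(s))/n(d)$ tends to $L_k$ in probability on $S_d$.
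\end{proposition}

\begin{proof}
We have $0\le w_k\le w_h=v(\det)$. By \eqref{eq:ineq} and Kingman's theorem \cite{Ki}, $w_k(A_m)/m$ converges almost everywhere on $\Z_p^r$ to a constant $L_k$. The sequence $(L_k)$ is convex, and $0\le L_k\le L_h<\infty$.

\smallskip\noindent\emph{Step 1: short products.}
Write $n=n(d)$ and $N=\lfloor\frac12\log_qd\rfloor$. The reduction modulo $q^N$ of a random element of $S_d$ is within $rq^N/d$ of the uniform distribution in total variation, and $q^N/d\to0$. Since $n=O(N)$, we can fix an integer $b\ge2$ with $2\lceil n/b\rceil(L_h+2)\le N$ for all large $d$.

Let $\lfloor n/b\rfloor\le m\le2\lceil n/b\rceil$ and $0<\varepsilon<1$. By (1), $A_m(s)$ modulo $q^{N-m}$ depends only on $s$ modulo $q^N$. As $m(L_k+\varepsilon)<N-m$, so does the condition
\[
|w_k(A_m(s))-mL_k|\le\varepsilon m .
\]
We have $m\to\infty$, since $n\ge\log_qd$. So the Haar measure of this condition tends to $1$, and hence so does its probability on $S_d$.

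From now on $o(n)$ denotes a quantity whose ratio to $n$ tends to $0$ in probability. Cut the product into $b$ blocks, $A_n(s)=U_b\cdots U_1$, each of length $\lfloor n/b\rfloor$ or $\lceil n/b\rceil$. Take indices modulo $b$. Since $\delta^ns=s$, each $U_j$ and each $U_{j+1}U_j$, including $U_1U_b$, has the form $A_m(\delta^is)$ with $m$ as above. Since $\delta$ permutes $S_d$, we obtain
\begin{equation}\label{eq:blocks}
w_k(U_j)=\tfrac nbL_k+o(n),\qquad w_k(U_{j+1}U_j)=\tfrac{2n}bL_k+o(n).
\end{equation}
By \eqref{eq:ineq} it follows that $\nu_k(A_n(s))\ge nL_k+o(n)$, with equality for $k=0$ and $k=h$.

\smallskip\noindent\emph{Step 2: the vertices.}
Suppose that $0<k<h$ and that $\gamma:=L_{k+1}+L_{k-1}-2L_k$ is positive. The Smith normal form of $U_j$ gives
\[
\wedge^kU_j=c_j(\xi_j\eta_j+\rho_j).
\]
Here $v(c_j)=w_k(U_j)$, $\xi_j$ is a primitive column vector, $\eta_j$ is a primitive row vector, and the entries of $\rho_j$ have valuation at least
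\[
w_{k+1}(U_j)+w_{k-1}(U_j)-2w_k(U_j)=\gamma n/b+o(n).
\]
Up to an error of this size, $\wedge^k(U_{j+1}U_j)/c_{j+1}c_j$ equals $(\eta_{j+1}\xi_j)\,\xi_{j+1}\eta_j$. So \eqref{eq:blocks} forces $v(\eta_{j+1}\xi_j)=o(n)$. Up to an error of the same size,
\[
\frac{\Tr\wedge^kA_n(s)}{c_1\cdots c_b}\quad\text{equals}\quad\prod_{j=1}^b\eta_{j+1}\xi_j .
\]
As $b$ is fixed, this product has valuation $o(n)$, and it dominates the error. By \eqref{eq:ineq} we get $\nu_k(A_n(s))\le nL_k+o(n)$.

\smallskip\noindent\emph{Step 3: the other indices.}
We have proved the claim at the vertices of the polygon $k\mapsto L_k$. Between two consecutive vertices $L_k$ is affine in $k$, while $\nu_k$ is convex. Thus $\nu_k(A_n(s))\le nL_k+o(n)$ for all $k$, and Step 1 gives the opposite inequality.
\end{proof}

\begin{lemma}\label{lem:int}
If $g\in T$ is nonzero, then $v(g)$ is integrable on $\Z_p^r$.
\end{lemma}

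\begin{proof}
A substitution $u_i\mapsto u_i+u_r^{e_i}$, for $i<r$, preserves the Haar measure. After a suitable one, $g$ is the product of a unit of $T$ and a Weierstrass polynomial in $u_r$ \cite[5.2.2, 5.2.4]{BGR}. A unit has constant valuation. So it suffices to bound $\int_{\Z_p}v(t-\beta)\,dt$ uniformly for integral $\beta\in\overline K$. If $t_0\in\Z_p$ is closest to $\beta$, then $0\le v(t-\beta)\le v(t-t_0)$, and $\int_{\Z_p}v(t)\,dt<\infty$.
\end{proof}

\subsection{The limit slopes}
For $s\in S_d$, the map $F^{n(d)}=F_s\circ\dots\circ F_{\delta^{n(d)-1}s}$ is an automorphism of $H^i(s)$. The \emph{slopes} of $H^i(s)$ are the valuations of its eigenvalues divided by $n(d)$, listed in increasing order.

\begin{theorem}\label{thm:slopes}
Fix $i$. There are an integer $h\ge0$ and real numbers $\lambda_1\le\dots\le\lambda_h$ with the following property. For every $\varepsilon>0$, along every moderate sequence, the proportion of $s\in S_d$ such that $\dim H^i(s)=h$ and the $k$-th slope of $H^i(s)$ is within $\varepsilon$ of $\lambda_k$ for all $k$ tends to $1$.
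\end{theorem}

\begin{proof}
Let $C$ and $\Psi_a$ be as in Theorem~\ref{thm:main}. Choose a nonzero $\Delta\in T$ such that all the $H^j(C)[1/\Delta]$ are free. Then the cohomology of $C[1/\Delta]$ commutes with every base change. Let $h$ be the rank of $H^i(C)[1/\Delta]$, and choose a basis. It gives a basis of $H^i(s)$ whenever $\Delta(s)\neq0$.

In this basis $\Psi_a$ has a matrix with entries in $T[1/(\Delta\cdot\tau_a^*\Delta)]$. Write it as $A^{(a)}/g^{(a)}$, where $A^{(a)}\in M_h(\cO_K\langle u\rangle)$, and $g^{(a)}\in\cO_K\langle u\rangle$ is nonzero and divisible in $T$ by $\Delta\cdot\tau_a^*\Delta$. The points $s'$, for $s\in\Sigma$ with $a(s)=a$, are dense in $\Z_p^r$. So $g^{(a)}$ is nonzero at one of them, and the bijectivity of $F_s$ shows that $\det A^{(a)}\ne0$.

Put $A(s)=A^{(a(s))}(s')$ and $g(s)=g^{(a(s))}(s')$. Both functions satisfy condition (1) of Proposition~\ref{prop:erg}, and they satisfy (2) by Lemma~\ref{lem:int}. Let $L_k$ be the constants for $A$, and let $L$ be the constant $L_1$ for the $1\times1$ matrix $g$. With $n=n(d)$, the ratio $v(g_n(s))/n$ tends to $L$ in probability. In particular $g_n(s)\ne0$ with probability tending to $1$. For such $s$, the function $\Delta$ does not vanish on the orbit of $s$, the space $H^i(s)$ has dimension $h$, and $F^{-n}$ has matrix $A_n(s)/g_n(s)$. The slopes therefore converge in probability to the numbers $L-(L_k-L_{k-1})$, for $1\le k\le h$.
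\end{proof}

\begin{corollary}\label{cor:covers}
Let $X_d\to X$ be the cover $y_1^d=f_1,\dots,y_r^d=f_r$. For every bounded continuous function $\psi$ on $\mathbb R$, along every moderate sequence,
\[
\frac1{d^r}\sum_\lambda\psi(\lambda)\longrightarrow\psi(\lambda_1)+\dots+\psi(\lambda_h),
\]
where $\lambda$ runs, with multiplicities, over the valuations of the eigenvalues of Frobenius on $H^i_{\rig}(X_d,M)$.
\end{corollary}

\begin{proof}
The cover is finite \'etale. The direct image of the constant isocrystal is $\bigoplus_{s\in S_d}f^s$, with $y^j$ spanning $f^{j/d}$. Hence $H^i_{\rig}(X_d,M)=\bigoplus_{s\in S_d}H^i(s)$, and Frobenius acts through the maps $F_s$. The dimensions of the $H^i(s)$ are bounded by the rank of $C^i$, so the exceptional $s$ in Theorem~\ref{thm:slopes} contribute $o(d^r)$.
\end{proof}

\subsection{Note}\label{sec:note}
The analytic structure in Theorem~\ref{thm:main} is the one supplied by logarithmic crystalline cohomology. We have compared it with rational de Rham bases only under the hypotheses of Proposition~\ref{prop:rational}. We make no such claim for an arbitrary algebraic lifting with irregular singularities. We do not determine the optimal radius of analyticity of $\Gamma^\pm$, and we do not know whether Theorem~\ref{thm:slopes} holds without the condition $n(d)=O(\log d)$.

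\end{document}
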